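\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\newcommand{\T}{\mathbb T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\LL}{\mathbf L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Viscosity Solutions to the Hamilton--Jacobi Equations of Macroscopic Fluctuation Theory, and Large Deviations for Reaction--Diffusion Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a comparison principle for the Hamilton--Jacobi equations of macroscopic fluctuation theory with bounded densities. The dimension is arbitrary, the diffusivity and the mobility are nonlinear and matrix-valued, and reactions are allowed. No gradient flow structure and no concavity of the coefficients is assumed. The value functional of the associated control problem is shown to be the only viscosity solution. As a consequence, we obtain the full dynamical large deviation principle for Glauber--Kawasaki dynamics with arbitrary positive local flip rates.
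\end{abstract}

\section{Introduction}

Crandall and Lions \cite{CL} treated Hamilton--Jacobi (HJ) equations with an unbounded drift in Hilbert space by requiring the data to be continuous in a weaker norm, a property called $B$-continuity. Zhou \cite{Z} dispensed with this requirement for path-dependent equations, and Tang and Zhou \cite{TZ} extended his method to second order equations. In these works the Hamiltonian is continuous in the momentum for the Hilbert norm.

This continuity fails for the HJ equations of hydrodynamic large deviations, which involve the spatial gradient of the momentum. Feng and Kurtz \cite{FK} made the comparison principle for such equations the basis of a general approach to large deviations. Comparison is known for constant mobility, where the $H^{-1}$ distance is available, and for linear mobility, where the Wasserstein distance is; see \cite{FK,FKa,FMZ}, and \cite{BeL} for recent results on Wasserstein spaces. Conforti, Kraaij and Tonon \cite{CKT} proved it whenever the drift is a gradient flow satisfying an evolution variational inequality in the metric defined by the control. For nonlinear mobilities, the known criteria for that inequality ask for a concave mobility and a generalized McCann condition \cite{CLSS}. To our knowledge, comparison has remained open for general transport coefficients, and for lattice gases with reactions.

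Let $X$ be the set of measurable densities $\rho:\T\to[0,1]$ on the unit torus, with the weak topology of $L^2$. We study the controlled equation
\begin{equation}\label{state}
\partial_s\pi=\operatorname{div}\big(D(\pi)\nabla\pi-2\chi(\pi)\nabla G\big)+b_+(\pi)e^{G}-b_-(\pi)e^{-G}.
\end{equation}
Here $D$ is the diffusivity, $\chi$ the mobility, $b_\pm$ the birth and death rates, and $G$ the control. The Hamiltonian of macroscopic fluctuation theory \cite{MFT,JLV} is
\begin{equation}\label{ham}
\HH(\rho,p)=\int_{\T}\Big[-\nabla p\cdot D(\rho)\nabla\rho+\nabla p\cdot\chi(\rho)\nabla p+\sum_\pm b_\pm(\rho)(e^{\pm p}-1)\Big]dx .
\end{equation}
Let $I$ be the action dual to $\HH$, defined in \eqref{action} below. Given rewards $\ell$ and $g$, the value functional is
\begin{equation}\label{value}
U(t,\rho)=\sup_{\pi:\,\pi_t=\rho}\Big\{g(\pi_T)+\int_t^T\ell(s,\pi_s)\,ds-I_{[t,T]}(\pi)\Big\},
\end{equation}
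and its HJ equation is
\begin{equation}\label{hj}
\partial_tU+\HH(\rho,\partial_\rho U)+\ell(t,\rho)=0\quad\text{on }[0,T)\times X,\qquad U(T,\cdot)=g .
\end{equation}
We prove comparison for semicontinuous viscosity solutions of \eqref{hj} (Theorem \ref{comp}), and deduce that $U$ is the only solution (Theorem \ref{uniq}). The test functions are just the cylindrical ones, plus small multiples of $\|\rho\|_2^2$. When $D$ is constant, the proof also covers Hamiltonians that are not convex in $p$ (Theorem \ref{nonconvex}).

These results settle a question on particle systems. Jona-Lasinio, Landim and Vares \cite{JLV} studied in 1993 the large deviations of exclusion dynamics with superposed spin flips. Their lower bound holds along smooth trajectories. It was extended to all trajectories, in one dimension, by Bodineau and Lagouge \cite{BL} for concave monotone rates $b_\pm$, and by Landim and Tsunoda \cite{LT} for concave rates. Concavity is a real restriction. In the standard example of De Masi, Ferrari and Lebowitz \cite{DFL},
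\[
b_+(a)=b_-(1-a)=(1-a)\big(1+\vartheta(2a-1)\big)^2,\qquad 0\le\vartheta<1 .
\]
These rates are concave exactly when $\vartheta\le\frac12$, while the reaction is bistable exactly when $\vartheta>\frac12$. Theorem \ref{ldp} gives the full principle for all positive local flip rates, in every dimension.

The difficulty lies in the mobility. Penalizing the difference $r=\rho-\mu$ by $\frac\Lambda2\|r\|_2^2$ produces an error $\Lambda^2\int|r||\nabla r|^2$, which the dissipation $\Lambda\int|\nabla r|^2$ does not absorb. The norm adapted to \eqref{state} is that of $L^1$, and it is not differentiable.

Our approach has a parallel in \cite{Z}. Faced with the nonsmooth supremum norm, Zhou replaced it by a smooth gauge whose gradient has a favourable sign against the unbounded term, and doubled the variables with that gauge. We construct such a gauge for the $L^1$ norm (Lemma \ref{gauge}). It combines a logarithmic rounding of $|r|$ with an average over many dyadic scales of mollification. The average makes the gauge cylindrical while keeping the commutator errors small. The variational principle used in \cite{Z} is not needed here, because $X$ is compact.

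Several ingredients have known sources. The rounding goes back to Yamada and Watanabe \cite{YW}. Fehrman and Gess \cite{FG} used $L^1$ contraction to match large deviation bounds for conservative equations. The estimate on the sum over scales is akin to an inequality of Nguyen \cite{N}. An energy is used as a test function in \cite{I,FK}, and multiplying one solution by a constant close to $1$ is a standard device for convex Hamiltonians. We do not treat degenerate diffusivities, unbounded densities, boundary reservoirs or several species.

Section 2 sets up the control problem and constructs the gauge. Section 3 defines viscosity solutions and obtains a subsolution and a supersolution from the control problem. Section 4 contains the comparison theorem and its consequences, and Section 5 the large deviation principle. A compactness lemma is proved in the Appendix.

\section{Preliminary work}

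Integrals without a domain are over $\T$, and functions on $\T$ are regarded as periodic functions on $\R^d$. We write $\la\cdot,\cdot\ra$ for the scalar product of $L^2$ and $\|\cdot\|_q$ for the norm of $L^q$. The space $X$ is compact and is metrized by the $H^{-1}$ norm. Put
\[
X^1=X\cap H^1,\qquad S(\rho)=\tfrac12\|\rho\|_2^2 .
\]
The functional $S$ is lower semicontinuous on $X$, and \eqref{ham} is defined for $\rho\in X^1$ and $p\in H^1\cap L^\infty$. The following assumptions are in force, with constants $\nu,L>0$ and $L_D\ge0$.

\begin{hyp}\label{hyp}
\begin{itemize}
\item[(i)] For $a,a'\in[0,1]$, $D(a)$ is a symmetric $d\times d$ matrix, $D(a)\ge\nu\,\mathrm{Id}$, and $|D(a)-D(a')|\le L_D|a-a'|^{1/2}$.
\item[(ii)] $\chi(a)$ is symmetric and nonnegative, $\chi$ is $L$-Lipschitz, and $\chi(0)=\chi(1)=0$.
\item[(iii)] $b_\pm$ are nonnegative and $L$-Lipschitz, $b_+(1)=b_-(0)=0$, and
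\[
b_\pm(a)\le(1+L|a-a'|)\,b_\pm(a')\quad\text{whenever }\pm(a-a')\ge0 .
\]
\item[(iv)] $g$ is continuous on $X$. The function $\ell$ is bounded on $[0,T]\times X$ and uniformly continuous for the distance $|t-s|+\|\rho-\mu\|_1$.
\end{itemize}
\end{hyp}

Condition (iii) holds if $b_\pm=0$. It also holds, for some $L$, if $b_+(a)/(1-a)$ and $b_-(a)/a$ are positive Lipschitz functions on $[0,1]$. Set $\eps_0=\min\{1,\nu/(2L)\}$, so that
\begin{equation}\label{coer}
\eps D-\eps^2\chi\ge\tfrac12\nu\eps\,\mathrm{Id}\qquad(0<\eps\le\eps_0).
\end{equation}

Let $\mathcal T$ be the class of cylindrical functionals
\[
\varphi(t,\rho)=f(t,\la\rho,e_1\ra,\dots,\la\rho,e_n\ra),\qquad f\in C^1,\quad e_i\in C^\infty(\T).
\]
The $L^2$ gradient $\partial_\rho\varphi$ is a linear combination of the $e_i$.

Fix an even Schwartz function $\kappa\ge0$ on $\R^d$ with integral $1$ and compactly supported Fourier transform, and put $\kappa_k(x)=2^{kd}\kappa(2^kx)$. Then $\kappa_k*\rho$ depends on finitely many Fourier coefficients of $\rho$.

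A \emph{path} on $[t,t']$ is an element of $C([t,t'];X)\cap L^2(t,t';H^1)$. A \emph{field} is a map $G$ from $[t,t']$ to $C^\infty(\T)$ that is constant on each interval $[t_i,t_{i+1})$ of some finite partition. Define
\begin{equation}\label{action}
\begin{gathered}
J_G(\pi)=\sum_i\la\pi_{t_{i+1}}-\pi_{t_i},G_{t_i}\ra-\int_t^{t'}\HH(\pi_s,G_s)\,ds,\\
I_{[t,t']}(\pi)=\sup_GJ_G(\pi).
\end{gathered}
\end{equation}
The action $I$ is nonnegative and additive over adjacent intervals. Summation by parts and mollification in time show that it equals the usual supremum over functions $G$ smooth in $(s,x)$. The supremum in \eqref{value} is taken over paths on $[t,T]$.

Denote by $\HH'(\rho,G)p$ the derivative of $\HH(\rho,\cdot)$ at $G$ in the direction $p$. We say that a path is \emph{steered} by the field $G$ if it is a weak solution of \eqref{state}, that is,
\[
\tfrac{d}{ds}\la\pi_s,p\ra=\HH'(\pi_s,G_s)p\qquad\text{for all }p\in C^\infty(\T).
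\]
Put
\[
\LL(\rho,G)=\HH'(\rho,G)G-\HH(\rho,G)=\int\Big[\nabla G\cdot\chi(\rho)\nabla G+\sum_\pm b_\pm(\rho)\big(1-e^{\pm G}\pm Ge^{\pm G}\big)\Big].
\]

\begin{lemma}\label{steer}
For every $(t,\rho)$ and every field $G$ on $[t,T]$, there is a path with $\pi_t=\rho$ that is steered by $G$. Every path steered by $G$ satisfies
\[
I_{[t,T]}(\pi)=J_G(\pi)=\int_t^T\LL(\pi_s,G_s)\,ds .
\]
\end{lemma}

\begin{proof}
Extend $D,\chi,b_\pm$ continuously by constants outside $[0,1]$. Given $\bar\pi\in L^2((t,T)\times\T)$, solve the linear equation obtained from \eqref{state} by evaluating these coefficients at $\bar\pi$. The solution is bounded in $L^2(t,T;H^1)\cap H^1(t,T;H^{-1})$ independently of $\bar\pi$, and it depends continuously on $\bar\pi$ in $L^2$. Schauder's theorem gives a fixed point $\pi$. Since $\chi=b_+=0$ above $1$ and $\chi=b_-=0$ below $0$, testing with $(\pi-1)^+$ and $\pi^-$ shows that $0\le\pi\le1$.

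If $\pi$ is steered by $G$, then $J_{G'}(\pi)=\int_t^T[\HH'(\pi,G)G'-\HH(\pi,G')]\,ds$ for every field $G'$. By convexity of $\HH(\rho,\cdot)$, this is largest at $G'=G$.
\end{proof}

\begin{lemma}\label{chain}
For every path on $[t,t']$, every $\varphi\in\mathcal T$ and every $\eps\ge0$,
\begin{equation}\label{chainineq}
\Big[\varphi(s,\pi_s)+\eps S(\pi_s)\Big]_{s=t}^{s=t'}\le I_{[t,t']}(\pi)+\int_t^{t'}\big[\partial_t\varphi+\HH(\pi_s,\partial_\rho\varphi+\eps\pi_s)\big]ds .
\end{equation}
In particular, $\int_t^{t'}\|\nabla\pi_s\|_2^2\,ds\le C(1+I_{[t,t']}(\pi))$.
\end{lemma}

\begin{proof}
Suppose first that $\eps=0$, and take a partition of $[t,t']$. By the mean value theorem, the increment of $\varphi(s,\pi_s)$ on $[t_i,t_{i+1}]$ equals
\[
\partial_t\varphi(z_i)(t_{i+1}-t_i)+\la\partial_\rho\varphi(z_i),\pi_{t_{i+1}}-\pi_{t_i}\ra
\]
for some $z_i$ on the segment joining $(t_i,\pi_{t_i})$ to $(t_{i+1},\pi_{t_{i+1}})$. Use the field $G_{t_i}=\partial_\rho\varphi(z_i)$ in \eqref{action}. As the mesh tends to zero, $G_s\to\partial_\rho\varphi(s,\pi_s)$ in $C^2(\T)$ uniformly in $s$, and \eqref{chainineq} follows.

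For $\eps>0$, apply this case to $\varphi+\eps S(\kappa_k*\rho)\in\mathcal T$. We may let $k\to\infty$, because $\kappa_k*\kappa_k*\pi$ is bounded and tends to $\pi$ in $L^2(t,t';H^1)$. The last assertion is the case $\varphi=0$, $\eps=\eps_0$, combined with \eqref{coer}.
\end{proof}

\begin{lemma}\label{compact}
Let $(t_n,\rho_n)\to(t,\rho)$. Let $\pi^n$ be paths on $[t_n,T]$ that start at $\rho_n$ and have bounded action, extended by $\rho_n$ on $[0,t_n]$. Then a subsequence converges in $C([0,T];X)$ to a limit $\pi$, which is a path on $[t,T]$ starting at $\rho$. Along this subsequence:
\begin{itemize}
\item[(i)] $\int_{t\vee t_n}^T\|\pi^n_s-\pi_s\|_2^2\,ds\to0$;
\item[(ii)] $I_{[t,T]}(\pi)\le\liminf I_{[t_n,T]}(\pi^n)$;
\item[(iii)] if all $\pi^n$ are steered by the same field, so is $\pi$.
\end{itemize}
\end{lemma}

The proof is in the Appendix.

We now construct the gauge. For $M\ge2$, let $\psi$ be the smooth even convex function with $\psi(0)=0$ and
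\[
\psi'(s)=\frac{\arsinh(Ms)}{\arsinh M}.
\]
On $[-1,1]$ we have $|\psi'|\le1$ and $\psi(s)\le|s|$, and $\psi(s)\to|s|$ uniformly as $M\to\infty$. Moreover,
\begin{equation}\label{psi}
0<\psi''\le M,\qquad \Big(|s|+\frac1M\Big)\psi''(s)\le\frac{2}{\arsinh M}.
\end{equation}
For an integer $K\ge1$, define
\begin{equation}\label{Psi}
\Psi(r)=\frac1K\sum_{k=K+1}^{2K}\int\psi(\kappa_k*r),\qquad
\partial\Psi(r)=\frac1K\sum_{k=K+1}^{2K}\kappa_k*\psi'(\kappa_k*r).
\end{equation}
Thus $\Psi$ is cylindrical and $\partial\Psi$ is its gradient. For $\rho,\mu\in X^1$ we use the notation
\[
r=\rho-\mu,\qquad r_k=\kappa_k*r,\qquad \cE=\|\nabla\rho\|_2^2+\|\nabla\mu\|_2^2,
\]
\[
\omega_k(x)=\int_{\R^d}\kappa_k(z)\big(|\rho(x-z)-\rho(x)|+|\mu(x-z)-\mu(x)|\big)dz .
\]
The next lemma says that the error due to mollification is summable over the scales.

\begin{lemma}\label{scales}
There is $C$, depending only on $\kappa$ and $d$, such that for all $\rho,\mu\in X^1$,
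\[
\sum_{k\ge1}\int\omega_k|\nabla r_k|^2\le C\cE .
\]
\end{lemma}

\begin{proof}
Let $m$ be the Hardy--Littlewood maximal function of $|\nabla\rho|+|\nabla\mu|$, so that $\|m\|_2^2\le C\cE$. Convolution of $|\nabla\rho|+|\nabla\mu|$ with any normalized dilate of $\kappa(z)$ or of $|z|\kappa(z)$ is bounded by $Cm$ \cite[Chapter III]{St}. For almost all $(x,z)$,
\[
|\rho(x-z)-\rho(x)|\le|z|\int_0^1|\nabla\rho(x-sz)|\,ds,
\]
and the same holds for $\mu$. Since also $|r|\le1$, we get almost everywhere
\[
\omega_k\le C\min\{1,2^{-k}m\},\qquad|\nabla r_k|\le C\min\{m,2^k\}.
\]
Therefore
\[
\sum_k\omega_k|\nabla r_k|^2\le C\sum_{2^k\ge m}2^{-k}m^3+C\sum_{2^k<m}4^k\le Cm^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{gauge}
For each $\eta\in(0,1)$ there is $M_0$ with the following property. If $M\ge M_0$ and $\theta>0$, then $K$ can be chosen so that the statements below hold for all $\rho,\mu\in X$, with $r=\rho-\mu$ and $p=\partial\Psi(r)$.
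\begin{itemize}
\item[(i)] $0\le\Psi(r)\le\|r\|_1$ and $\|p\|_\infty\le1$. The Fourier coefficients of $r$ satisfy $|\hat r(j)|\le2(\Psi(r)+\eta)$ for $|j|\le1/\eta$.
\item[(ii)] If $\rho,\mu\in X^1$, then
\[
\|r\|_1\le\Psi(r)+\eta+\theta\sqrt\cE,\qquad\|p-\psi'(r)\|_1\le\theta\sqrt\cE .
\]
\item[(iii)] If $\rho,\mu\in X^1$ and $F=D(\rho)\nabla\rho-D(\mu)\nabla\mu$, then
\begin{equation}\label{diss}
-\int\nabla p\cdot F+\frac1\eta\int\Big(|r|+\frac1M\Big)|\nabla p|^2\le(L_D\eta+\theta)\,\cE .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Put $L'=(1+L_D)/\eta$. Choose $M_0$ so that, for $M\ge M_0$, we have $\psi(s)\ge|s|-\eta$ on $[-1,1]$ and $2L'\le\nu\arsinh M$. Then
\[
\frac1K\sum_k\|r_k\|_1\le\Psi(r)+\eta .
\]
For large $K$, $\|r_k\|_1\ge|\hat r_k(j)|\ge\frac12|\hat r(j)|$ whenever $k>K$ and $|j|\le1/\eta$. This gives the last claim of (i), and the others are clear from \eqref{Psi}.

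For $f\in H^1$ we have $\|f-\kappa_k*f\|_2\le C2^{-k}\|\nabla f\|_2$. Applying this to $r$ and to $\psi'(r)$ gives
\[
\|r-r_k\|_2\le C2^{-k}\sqrt\cE,\qquad\|\kappa_k*\psi'(r_k)-\psi'(r)\|_2\le CM2^{-k}\sqrt\cE .
\]
Hence (ii) holds for large $K$.

For (iii), let $w_k=\psi''(r_k)\nabla r_k$, so that $\nabla p=K^{-1}\sum_k\kappa_k*w_k$. By Jensen's inequality, $|\nabla p|^2\le K^{-1}\sum_k\kappa_k*|w_k|^2$. Since $\kappa$ is even, the left side of \eqref{diss} is at most $K^{-1}\sum_kA_k$, where
\[
A_k=-\int w_k\cdot(\kappa_k*F)+\frac1\eta\int\Big(\kappa_k*|r|+\frac1M\Big)|w_k|^2 .
\]
We have $|r|\le|r_k|+\omega_k$, and so $\kappa_k*|r|\le|r|+\omega_k\le|r_k|+2\omega_k$.

Next, write $(\kappa_k*F)(x)=D(\rho(x))\nabla r_k(x)+R_k(x)$, with
\begin{align*}
R_k(x)=\int_{\R^d}\kappa_k(x-y)\Big[&\big(D(\rho(y))-D(\rho(x))\big)\nabla\rho(y)\\
&-\big(D(\mu(y))-D(\rho(x))\big)\nabla\mu(y)\Big]dy .
\end{align*}
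Let $E_k=\kappa_k*(|\nabla\rho|^2+|\nabla\mu|^2)$, which has integral $\cE$. The Cauchy--Schwarz inequality and the H\"older bound on $D$ give
\[
|R_k|^2\le L_D^2E_k(\omega_k+|r|)\le L_D^2E_k(|r_k|+2\omega_k).
\]
Consequently,
\[
|w_k||R_k|\le L_D\eta E_k+\frac{L_D}{\eta}(|r_k|+2\omega_k)|w_k|^2 .
\]
Combining these bounds with $D\ge\nu\,\mathrm{Id}$, we find
\begin{align*}
A_k\le L_D\eta\,\cE&+\int\Big[-\nu+L'\Big(|r_k|+\frac1M\Big)\psi''(r_k)\Big]\psi''(r_k)|\nabla r_k|^2\\
&+2L'M^2\int\omega_k|\nabla r_k|^2 .
\end{align*}
The bracket is nonpositive by \eqref{psi} and the choice of $M_0$. Lemma \ref{scales} now yields
\[
\frac1K\sum_kA_k\le\Big(L_D\eta+\frac{CL'M^2}K\Big)\cE,
\]
which proves \eqref{diss} for large $K$.
\end{proof}

\section{Viscosity solutions to the HJ equation: Existence theorem}

\begin{definition}\label{visc}
A bounded upper semicontinuous function $u$ on $[0,T]\times X$ is a \emph{viscosity subsolution} of \eqref{hj} if $u(T,\cdot)\le g$ and the following holds. Whenever $\varphi\in\mathcal T$, $0<\eps\le\eps_0$, and $u-\varphi-\eps S$ has a global maximum at $(t,\rho)$ with $t<T$, then $\rho\in X^1$ and
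\begin{equation}\label{sub}
\partial_t\varphi(t,\rho)+\HH\big(\rho,\partial_\rho\varphi(t,\rho)+\eps\rho\big)+\ell(t,\rho)\ge0 .
\end{equation}
A bounded lower semicontinuous function $v$ is a \emph{viscosity supersolution} if $v(T,\cdot)\ge g$ and the following holds. Whenever $\varphi\in\mathcal T$, $0<\eps\le\eps_0$, and $v-\varphi+\eps S$ has a global minimum at $(t,\rho)$ with $t<T$, then $\rho\in X^1$ and
\begin{equation}\label{super}
\partial_t\varphi(t,\rho)+\HH\big(\rho,\partial_\rho\varphi(t,\rho)-\eps\rho\big)+\ell(t,\rho)\le0 .
\end{equation}
A \emph{viscosity solution} is a function with both properties.
\end{definition}

The requirement $\rho\in X^1$ amounts to giving the Hamiltonian outside $X^1$ the value $-\infty$ in \eqref{sub} and $+\infty$ in \eqref{super}, as the dissipation of $S$ dictates.

Let $V\le U$ be the functional obtained by restricting the supremum in \eqref{value} to paths steered by some field, and let $V_*$ be its lower semicontinuous envelope. Both $U$ and $V$ are bounded, because paths steered by $G=0$ have zero action.

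\begin{theorem}\label{exist}
$U$ is a viscosity subsolution of \eqref{hj}, and $V_*$ is a viscosity supersolution.
\end{theorem}

\begin{proof}
We use the following fact twice. Let $\rho_n\to\rho$ in $X$, with $\rho_n$ bounded in $H^1$. Then $\rho\in X^1$, $\rho_n\to\rho$ in $L^2$, and $Q(\rho_n)\nabla\rho_n\rightharpoonup Q(\rho)\nabla\rho$ in $L^2$ for every continuous matrix function $Q$. If $Q$ is symmetric and nonnegative, applying this to $Q^{1/2}$ gives
\begin{equation}\label{lsc}
\int\nabla\rho\cdot Q(\rho)\nabla\rho\le\liminf\int\nabla\rho_n\cdot Q(\rho_n)\nabla\rho_n .
\end{equation}

By Lemma \ref{compact}, $U$ is upper semicontinuous and the supremum in \eqref{value} is attained. Clearly $U(T,\cdot)=g$. Let $U-\varphi-\eps S$ have a maximum at $(t,\rho)$ with $t<T$, and let $\pi$ be optimal for $U(t,\rho)$. For $s>t$, additivity of the action gives
\[
U(t,\rho)\le\int_t^s\ell\,d\sigma-I_{[t,s]}(\pi)+U(s,\pi_s).
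\]
By maximality and Lemma \ref{chain},
\[
\int_t^s\big[\partial_t\varphi+\HH(\pi_\sigma,\partial_\rho\varphi+\eps\pi_\sigma)+\ell\big]d\sigma\ge0\qquad(t<s\le T).
\]
So there are times $s_n\downarrow t$ at which $\pi_{s_n}\in X^1$ and the integrand is nonnegative. The integrand is the sum of
\[
-\int\nabla\pi\cdot(\eps D-\eps^2\chi)(\pi)\nabla\pi,
\]
terms linear in $\nabla\pi$ with bounded coefficients, and bounded terms. By \eqref{coer}, $\pi_{s_n}$ is bounded in $H^1$. Hence $\rho\in X^1$, and \eqref{lsc} gives \eqref{sub}.

Applying Lemma \ref{compact} to paths steered by $0$, with $t_n\to T$, shows that $V_*(T,\cdot)\ge g$. Let $V_*-\varphi+\eps S$ have a minimum at $(t,\rho)$ with $t<T$, and fix $G\in C^\infty(\T)$. Choose $(t_n,\rho_n)\to(t,\rho)$ with $V(t_n,\rho_n)\to V_*(t,\rho)$, and paths $\pi^n$ from $(t_n,\rho_n)$ steered by the constant field $G$. Steered paths can be concatenated, so for $s>t_n$,
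\[
V(t_n,\rho_n)\ge\int_{t_n}^s\big[\ell(\sigma,\pi^n_\sigma)-\LL(\pi^n_\sigma,G)\big]d\sigma+V(s,\pi^n_s).
\]
Lemma \ref{compact} provides a path $\pi$ from $(t,\rho)$, steered by $G$, such that
\[
V_*(t,\rho)\ge\int_t^s\big[\ell(\sigma,\pi_\sigma)-\LL(\pi_\sigma,G)\big]d\sigma+V_*(s,\pi_s)\qquad(t<s\le T).
\]
Since $\pi\in L^2(t,T;H^1)$ and $\partial_s\pi\in L^2(t,T;H^{-1})$, the ordinary chain rule applies to $\varphi-\eps S$. Minimality therefore gives
\[
\int_t^s\big[\partial_t\varphi+\HH'(\pi_\sigma,G)(\partial_\rho\varphi-\eps\pi_\sigma)-\LL(\pi_\sigma,G)+\ell\big]d\sigma\le0 .
\]
The quadratic part of this integrand is $\eps\int\nabla\pi\cdot D(\pi)\nabla\pi$. Arguing as before, we obtain $\rho\in X^1$ and
\[
\partial_t\varphi(t,\rho)+\HH(\rho,G)+\HH'(\rho,G)(P-G)+\ell(t,\rho)\le0,\qquad P=\partial_\rho\varphi(t,\rho)-\eps\rho .
\]
Taking $G=\kappa_k*P$ and letting $k\to\infty$ proves \eqref{super}.
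\end{proof}

\section{Viscosity solutions to the HJ equation: Uniqueness theorem}

Our main result is the following.

\begin{theorem}\label{comp}
Assume Hypothesis \ref{hyp}. If $u$ is a viscosity subsolution and $v$ a viscosity supersolution of \eqref{hj}, then $u\le v$ on $[0,T]\times X$.
\end{theorem}

We draw two consequences before giving the proof.

\begin{theorem}\label{uniq}
Under Hypothesis \ref{hyp}, $U$ is continuous, equals $V$, and is the unique viscosity solution of \eqref{hj}.
\end{theorem}

\begin{proof}
Theorems \ref{exist} and \ref{comp} give $U\le V_*\le V\le U$. So $U=V_*$ is both a subsolution and a supersolution. Uniqueness follows from Theorem \ref{comp}.
\end{proof}

\begin{corollary}\label{dense}
Let $\pi$ be a path on $[0,T]$ with finite action. There are steered paths $\pi^n$ with $\pi^n_0=\pi_0$ such that $\pi^n\to\pi$ in $C([0,T];X)$ and $I_{[0,T]}(\pi^n)\to I_{[0,T]}(\pi)$.
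\end{corollary}

\begin{proof}
Take $g=0$ and $\ell(s,\rho)=-n\|\rho-\pi_s\|_{H^{-1}}$. Then $V(0,\pi_0)=U(0,\pi_0)\ge-I_{[0,T]}(\pi)$. Hence some steered path $\pi^n$ starting at $\pi_0$ satisfies
\[
I_{[0,T]}(\pi^n)+n\int_0^T\|\pi^n_s-\pi_s\|_{H^{-1}}\,ds\le I_{[0,T]}(\pi)+\frac1n .
\]
The claim follows from Lemma \ref{compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
\emph{Step 1. The auxiliary functional.} Suppose that $u-v=4\sigma>0$ at some point $(t_0,\rho_0)$. Put $\beta=\sigma/T$, and fix $\lambda\in[\frac12,1)$ such that
\[
(1-\lambda)\sup|v|\le\sigma/2,\qquad(1-\lambda)\sup|\ell|\le\beta/4 .
\]
Let $0<\eps\le\min\{\sigma,\eps_0/2\}$ and $\Lambda\ge1$. Let $\Psi$ be given by Lemma \ref{gauge}, with parameters $\eta,M,\theta$. Define
\begin{align*}
\Theta(t,\rho,s,\mu)={}&u(t,\rho)-\lambda v(s,\mu)-\Lambda\Psi(\rho-\mu)-\Lambda(t-s)^2\\
&-\eps S(\rho)-\eps S(\mu)-\beta(T-t).
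\end{align*}
This function is upper semicontinuous on a compact set. From now on, $(t,\rho,s,\mu)$ denotes a maximum point and $r=\rho-\mu$. Evaluating $\Theta$ at $(t_0,\rho_0,t_0,\rho_0)$ shows that the maximum is at least $\sigma$. With $C_0=\sup|u|+\sup|v|$, it follows that
\begin{equation}\label{apriori}
u(t,\rho)-\lambda v(s,\mu)\ge\sigma,\qquad\Psi(r)+(t-s)^2\le C_0/\Lambda .
\end{equation}

\emph{Step 2. If $\Lambda$ and $1/\eta$ are large enough, then $t,s<T$, whatever the other parameters.} Otherwise there is a sequence of maximum points with $\Lambda\to\infty$, $\eta\to0$ and $t\vee s=T$. By \eqref{apriori} and Lemma \ref{gauge}(i), $t-s\to0$ and every Fourier coefficient of $r$ tends to $0$. Along a subsequence, $(t,\rho)$ and $(s,\mu)$ therefore have a common limit $(T,\bar\rho)$. Semicontinuity and the terminal conditions give
\[
\sigma\le u(T,\bar\rho)-\lambda v(T,\bar\rho)\le(1-\lambda)v(T,\bar\rho)\le\sigma/2,
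\]
which is false.

\emph{Step 3. The viscosity inequalities.} Put $p=\partial\Psi(r)$ and $P=\Lambda p$. Since $\Psi$ is cylindrical, Definition \ref{visc} applies to $u$, and to $v$ with $\eps/\lambda$ in place of $\eps$. It gives $\rho,\mu\in X^1$ and
\begin{align*}
2\Lambda(t-s)-\beta+\HH(\rho,P+\eps\rho)+\ell(t,\rho)&\ge0,\\
2\Lambda(t-s)+\lambda\HH\Big(\mu,\frac{P-\eps\mu}\lambda\Big)+\lambda\ell(s,\mu)&\le0 .
\end{align*}
Below, $C$ and $C_1$ denote constants independent of $\eps,\Lambda,\eta,M,\theta$. Since $\ell$ is bounded and uniformly continuous,
\[
\ell(t,\rho)-\ell(s,\mu)\le\beta/4+C(|t-s|+\|r\|_1).
\]
Subtracting the two viscosity inequalities, we obtain
\begin{equation}\label{main}
\frac\beta2\le\HH(\rho,P+\eps\rho)-\lambda\HH\Big(\mu,\frac{P-\eps\mu}\lambda\Big)+C\big(|t-s|+\|r\|_1\big).
\end{equation}

\emph{Step 4. The difference of the Hamiltonians.} With $F$ as in Lemma \ref{gauge}, the diffusion terms contribute at most
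\begin{equation}\label{t1}
-\Lambda\int\nabla p\cdot F-\nu\eps\cE .
\end{equation}

For the mobility terms, write $|q|_a^2=q\cdot\chi(a)q$. Pointwise,
\begin{align*}
|\nabla P+\eps\nabla\rho|_\rho^2&\le|\nabla P+\eps\nabla\rho|_\mu^2+L|r|\,|\nabla P+\eps\nabla\rho|^2,\\
|\nabla P+\eps\nabla\rho|_\mu^2&\le\frac1\lambda|\nabla P-\eps\nabla\mu|_\mu^2+\frac{\eps^2}{1-\lambda}|\nabla\rho+\nabla\mu|_\mu^2 .
\end{align*}
So these terms contribute at most
\begin{equation}\label{t2}
2L\Lambda^2\int|r||\nabla p|^2+C\eps^2\cE .
\end{equation}

In the reaction terms we first replace $P$ by $\Lambda\psi'(r)$. Both functions are bounded by $\Lambda$. By Lemma \ref{gauge}(ii), the error is at most $C_2\theta\sqrt\cE$, where $C_2$ depends only on $\Lambda$ and $L$. The new momentum has the sign of $r$, so Lemma \ref{reaction} below applies at every point. The reaction terms thus contribute at most
\begin{equation}\label{t3}
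C(\|r\|_1+\eps)+C_2\theta\sqrt\cE .
\end{equation}

Assume that $\eta\le1/(2L\Lambda)$. By \eqref{diss}, the first terms of \eqref{t1} and \eqref{t2} have sum at most $\Lambda(L_D\eta+\theta)\cE$. By Lemma \ref{gauge}(ii) and \eqref{apriori},
\[
|t-s|+\|r\|_1\le\sqrt{C_0/\Lambda}+C_0/\Lambda+\eta+\theta\sqrt\cE .
\]
Hence \eqref{main} becomes
\begin{equation}\label{final}
\begin{aligned}
\frac\beta2\le{}&C_1\big(\eps+\Lambda^{-1/2}+\eta\big)+(C_1+C_2)\theta\sqrt\cE\\
&-\big(\nu\eps-C_1\eps^2-\Lambda(L_D\eta+\theta)\big)\cE .
\end{aligned}
\end{equation}

\emph{Step 5. Choice of the parameters.} Fix $\eps$ with $C_1\eps\le\min\{\beta/8,\nu/2\}$. Then fix $\Lambda$ large enough for Step 2, with $C_1\Lambda^{-1/2}\le\beta/8$. Take $\theta=\eta$ and $M=M_0(\eta)$. For all small $\eta$, \eqref{final} gives
\[
\frac\beta4\le C_1\eta+(C_1+C_2)\eta\sqrt\cE-\frac{\nu\eps}4\cE\le C_1\eta+\frac{(C_1+C_2)^2\eta^2}{\nu\eps}.
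\]
The right side tends to $0$ with $\eta$, a contradiction.
\end{proof}

The following lemma was used in Step 4.

\begin{lemma}\label{reaction}
Let $\mathsf R(a,y)=\sum_\pm b_\pm(a)(e^{\pm y}-1)$ and $\lambda\in[\frac12,1)$. There is $C=C(\lambda,L)$ such that
\[
\mathsf R(a,y+\eps a)-\lambda\mathsf R\Big(a',\frac{y-\eps a'}\lambda\Big)\le C(|a-a'|+\eps)
\]
for all $a,a',\eps\in[0,1]$ and all $y\in\R$ with $y(a-a')\ge0$.
\end{lemma}

\begin{proof}
Put $y'=y-\eps a'$ and $c=(1+L|a-a'|)e^{2\eps}$. For each sign,
\[
b_\pm(a)e^{\pm(y+\eps a)}\le c\,b_\pm(a')e^{\pm y'}+eL|a-a'| .
\]
Indeed, if $\pm(a-a')\ge0$, this follows from the inequality in Hypothesis \ref{hyp}(iii). Otherwise $\pm y\le0$, and it follows from the Lipschitz bound on $b_\pm$. Young's inequality gives
\[
ce^{z}-\lambda e^{z/\lambda}\le(1-\lambda)c^{1/(1-\lambda)}\qquad(z\in\R).
\]
Taking $z=\pm y'$, we see that each sign contributes at most
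\[
(1-\lambda)b_\pm(a')\big(c^{1/(1-\lambda)}-1\big)+(e+1)L|a-a'|\le C(|a-a'|+\eps).\qedhere
\]
\end{proof}

For a constant diffusivity, convexity in the momentum can be dropped.

\begin{theorem}\label{nonconvex}
Let $D\ge\nu\,\mathrm{Id}$ be a constant symmetric matrix, and replace \eqref{ham} by
\[
\HH(\rho,p)=\int\big[-\nabla p\cdot D\nabla\rho+h(\rho,\nabla p)\big],
\]
where
\begin{align*}
|h(a,q)-h(a',q)|&\le L|a-a'|(1+|q|^2),\\
|h(a,q)-h(a,q')|&\le L(1+|q|+|q'|)|q-q'| .
\end{align*}
Under Hypothesis \ref{hyp}(iv), every viscosity subsolution of \eqref{hj} lies below every viscosity supersolution.
\end{theorem}

\begin{proof}
Repeat Steps 1--3 with $\lambda=1$ and $\eps=1/M$. For $\eps\le\nu/(4L)$, the assumptions on $h$ and Young's inequality give
\[
h(a,q+\eps\zeta)-h(a',q-\eps\zeta')\le C(|a-a'|+\eps)(1+|q|^2)+\frac{\nu\eps}2\big(|\zeta|^2+|\zeta'|^2\big).
\]
Use this with $q=\Lambda\nabla p$, $\zeta=\nabla\rho$ and $\zeta'=\nabla\mu$. If $\eta\le1/(C\Lambda)$, then \eqref{main}, \eqref{t1} and \eqref{diss} with $L_D=0$ lead to
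\[
\frac\beta2\le C_1\big(M^{-1}+\Lambda^{-1/2}+\eta+\theta\sqrt\cE\big)-\Big(\frac\nu{2M}-\Lambda\theta\Big)\cE .
\]
Choose $\Lambda$ large, then $\eta$ small, then $M\ge M_0(\eta)$ large, and finally $\theta$ small. The right side is then less than $\beta/2$ for every $\cE\ge0$, a contradiction.
\end{proof}

\section{Large deviations for Glauber--Kawasaki dynamics}

Let $c$ be a strictly positive function on $\{0,1\}^{\mathbb Z^d}$ that is local, meaning that it depends on finitely many sites. On configurations $\xi\in\{0,1\}^{(\mathbb Z/N\mathbb Z)^d}$, consider the generator
\[
\mathcal A_Nf(\xi)=N^2\sum_{\{z,z'\}}\big[f(\xi^{zz'})-f(\xi)\big]+\sum_zc(\tau_z\xi)\big[f(\xi^z)-f(\xi)\big].
\]
The first sum runs over nearest-neighbour bonds. The configuration $\xi^{zz'}$ is obtained by exchanging the values at $z$ and $z'$, $\xi^z$ by flipping the value at $z$, and $\tau_z$ is the shift. Let $\pi^N\in X$ be the function equal to $\xi(z)$ on the cube $z/N+[0,1/N)^d$.

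For a local function $f$, let $\tilde f(a)$ be its mean under the Bernoulli product measure of density $a$. The macroscopic coefficients are
\[
D=\mathrm{Id},\qquad\chi(a)=a(1-a)\,\mathrm{Id},\qquad b_\pm=\tilde f_\pm,
\]
where $f_+=(1-\xi(0))c$ and $f_-=\xi(0)c$. They satisfy Hypothesis \ref{hyp}, because $b_+(a)/(1-a)$ and $b_-(a)/a$ are polynomials that are positive on $[0,1]$.

Let $\mathbb D$ be the Skorokhod space of $X$-valued curves on $[0,T]$. For $\gamma\in X$, put $I_\gamma(\pi)=I_{[0,T]}(\pi)$ if $\pi$ is a path with $\pi_0=\gamma$, and $I_\gamma(\pi)=+\infty$ otherwise.

\begin{theorem}\label{ldp}
Let $d\ge1$, and start the process from deterministic configurations such that $\pi^N_0\to\gamma$ in $X$. Then $(\pi^N_t)_{t\le T}$ satisfies the large deviation principle in $\mathbb D$, with speed $N^d$ and good rate function $I_\gamma$.
\end{theorem}

The proof follows the scheme of Kipnis, Olla and Varadhan \cite{KOV}. The new input is Corollary \ref{dense}.

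We quote the one-block and two-blocks estimates in the following form; see \cite[Section 2]{KOV} and \cite[Chapter 5 and Section 10.3]{KL}. Let $\mathsf m_N$ be the uniform measure on configurations, and put
\[
\mathcal D_N(\phi)=\sum_{\{z,z'\}}\int\big(\phi(\xi^{zz'})-\phi(\xi)\big)^2d\mathsf m_N,
\]
\[
W^f_{N,\alpha}(\xi)=N^{-d}\sum_z\big|\operatorname{Av}_yf(\tau_y\xi)-\tilde f\big(\operatorname{Av}_y\xi(y)\big)\big|,
\]
where $\operatorname{Av}_y$ is the average over $|y-z|_\infty\le\alpha N$. Then, for every local $f$ and every $C$,
\begin{equation}\label{blocks}
\lim_{\alpha\to0}\limsup_{N\to\infty}\ \sup\Big\{\int W^f_{N,\alpha}\,\phi^2d\mathsf m_N:\ \int\phi^2d\mathsf m_N=1,\ \mathcal D_N(\phi)\le CN^{d-2}\Big\}=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ldp}]
The level sets of $I_\gamma$ are compact by Lemma \ref{compact}. Let $\mathbb C_\gamma$ be the set of continuous curves in $X$ that start at $\gamma$. Writing the diffusion term of $\HH(\rho,G)$ as $\la\rho,\Delta G\ra$, we extend $J_G$ to all of $\mathbb C_\gamma$. We claim that
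\begin{equation}\label{Isup}
I_\gamma=\sup_GJ_G\qquad\text{on }\mathbb C_\gamma .
\end{equation}
The proof of \eqref{chainineq} for $\eps=0$ applies to any curve in $\mathbb C_\gamma$. Use it with $\varphi=S(\kappa_k*\rho)$. Since $\chi\le\frac14\mathrm{Id}$, we get
\[
\frac34\int_0^T\|\nabla\kappa_k*\pi_s\|_2^2\,ds\le\sup_GJ_G(\pi)+C\qquad\text{for all }k.
\]
So $\pi$ is a path whenever the supremum is finite, which proves \eqref{Isup}.

\emph{Step 1. Exponential martingales.} For $G\in C^\infty(\T)$, let
\[
\HH_N(\xi,G)=N^{-d}e^{-N^d\la\pi^N,G\ra}\mathcal A_Ne^{N^d\la\pi^N,G\ra}.
\]
Let $\mathbf e_1,\dots,\mathbf e_d$ be the unit vectors. By Taylor's formula, uniformly in $\xi$,
\begin{align*}
\HH_N(\xi,G)=\la\pi^N,\Delta G\ra+N^{-d}\sum_z\Big[&\frac12\sum_{i=1}^d\big(\xi(z+\mathbf e_i)-\xi(z)\big)^2\big(\partial_iG(z/N)\big)^2\\
&+\sum_\pm f_\pm(\tau_z\xi)\big(e^{\pm G(z/N)}-1\big)\Big]+O(N^{-1}).
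\end{align*}
In particular, $|\HH_N(\xi,G)|\le C_G$. For a field $G$, define $J^N_G$ by \eqref{action} with $\pi^N$ and $\HH_N$ in place of $\pi$ and $\HH$. Then $Z^N_G=\exp(N^dJ^N_G)$ is the terminal value of a martingale of mean one, and $Z^N_G\le\exp(C_GN^d)$.

\emph{Step 2. Tightness.} For $e\in C^\infty(\T)$ and $\Lambda>0$, Doob's inequality gives
\[
\mathbb P\Big(\sup_{s\le t\le s+\tau}|\la\pi^N_t-\pi^N_s,e\ra|\ge\delta\Big)\le2\exp\big(N^d(C_{\Lambda,e}\tau-\Lambda\delta)\big).
\]
Fix $k>0$. Using finitely many Fourier modes, we find for each $j$ a number $\tau_j>0$ such that, for large $N$, the modulus of continuity of $\pi^N$ at scale $\tau_j$ exceeds $1/j$ with probability at most $e^{-kN^d}$.

Let $\mathcal K_k\subset\mathbb C_\gamma$ be the compact set of curves that obey all these modulus bounds. By the Arzel\`a--Ascoli argument, every neighbourhood $O$ of $\mathcal K_k$ contains all curves that obey a certain finite number of the bounds and start close enough to $\gamma$. Thus
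\begin{equation}\label{tight}
\limsup_NN^{-d}\log\mathbb P(\pi^N\notin O)\le-k .
\end{equation}

\emph{Step 3. Replacement.} If $\phi$ has norm one in $L^2(\mathsf m_N)$, then
\[
\int\phi\,\mathcal A_N\phi\,d\mathsf m_N\le-\tfrac12N^2\mathcal D_N(\phi)+N^d\max c .
\]
Every configuration has $\mathsf m_N$-measure $2^{-N^d}$. The Feynman--Kac bound and \eqref{blocks} therefore give, for every $n>0$,
\[
\limsup_{\alpha\to0}\limsup_NN^{-d}\log\mathbb E\exp\Big(nN^d\int_0^TW^f_{N,\alpha}(\xi_s)\,ds\Big)\le\log2+T\max c .
\]
By Chebyshev's inequality, for every $\delta>0$,
\begin{equation}\label{superexp}
\lim_{\alpha\to0}\limsup_NN^{-d}\log\mathbb P\Big(\int_0^TW^f_{N,\alpha}(\xi_s)\,ds>\delta\Big)=-\infty .
\end{equation}

Define $J^\alpha_G$ like $J_G$, but with $\pi_s$ replaced in $\chi$ and $b_\pm$ by its moving average over cubes of side $2\alpha$. This functional is continuous on $\mathbb D$ at every $\pi\in\mathbb C_\gamma$, and $J_G^\alpha(\pi)\to J_G(\pi)$ as $\alpha\to0$. By the expansion in Step 1 and summation by parts,
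\[
|J^N_G-J^\alpha_G(\pi^N)|\le C_G\Big(\sum_f\int_0^TW^f_{N,\alpha}(\xi_s)\,ds+\alpha\Big)+o(1)\qquad(N\to\infty).
\]
Here $f$ ranges over $f_\pm$ and the functions $(\xi(\mathbf e_i)-\xi(0))^2$. Combine this with \eqref{superexp}. For every $\pi\in\mathbb C_\gamma$, every field $G$ and all $\delta,k>0$, we obtain a neighbourhood $O$ of $\pi$ such that
\begin{equation}\label{local}
\limsup_NN^{-d}\log\mathbb P\big(\pi^N\in O,\ |J^N_G-J_G(\pi)|>\delta\big)\le-k .
\end{equation}

\emph{Step 4. Upper bound.} Apply \eqref{local} to two fields $G$ and $G'$, and use $\mathbb EZ^N_{G'}=1$. Each $\pi\in\mathbb C_\gamma$ then has a neighbourhood $O$ with
\begin{equation}\label{two}
\limsup_NN^{-d}\log\mathbb E\big[Z^N_G;\,\pi^N\in O\big]\le\max\big\{J_G(\pi)-J_{G'}(\pi)+2\delta,\ C_G-k\big\}.
\end{equation}
Let $\mathcal F\subset\mathbb D$ be closed, and take $G=0$. At each point of $\mathcal F\cap\mathcal K_k$, use \eqref{Isup} to choose $G'$ with $J_{G'}(\pi)\ge\min\{k,I_\gamma(\pi)\}-\delta$. Finitely many of the resulting neighbourhoods cover $\mathcal F\cap\mathcal K_k$. Together with the complement of $\mathcal F$, they form a neighbourhood of $\mathcal K_k$. Using \eqref{tight} and letting $\delta\to0$ and $k\to\infty$, we get
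\[
\limsup_NN^{-d}\log\mathbb P(\pi^N\in\mathcal F)\le-\inf_{\mathcal F}I_\gamma .
\]

\emph{Step 5. Lower bound.} Let $\bar\pi$ start at $\gamma$ and be steered by a field $G$. It is the only such path. Indeed, the difference $r$ of two of them satisfies
\[
\tfrac12\tfrac d{ds}\|r\|_2^2\le-\|\nabla r\|_2^2+C_G\big(\|r\|_2\|\nabla r\|_2+\|r\|_2^2\big),
\]
and Gronwall's lemma applies.

Suppose that $\pi\in\mathbb C_\gamma$ and $J_G(\pi)=I_\gamma(\pi)$. Then $\pi$ is a path and $G$ maximizes $G'\mapsto J_{G'}(\pi)$. Varying $G$ in the directions $\mathbf 1_{[s,s')}e$ shows that $\pi$ is steered by $G$, so $\pi=\bar\pi$. Thus every $\pi\ne\bar\pi$ in $\mathbb C_\gamma$ admits a field $G'$ with $J_{G'}(\pi)>J_G(\pi)$. By \eqref{two}, it has a neighbourhood whose contribution to $\mathbb EZ^N_G$ tends to zero. The covering argument of Step 4, with $k>C_G$, now shows that
\[
\mathbb E\big[Z^N_G;\,\pi^N\in O\big]\to1\qquad\text{for every open }O\ni\bar\pi .
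\]
For small $O$, \eqref{local} and Lemma \ref{steer} bound this expectation by
\[
e^{N^d(I_\gamma(\bar\pi)+\delta)}\,\mathbb P(\pi^N\in O)+o(1).
\]
Hence, for every open $O\ni\bar\pi$,
\[
\liminf_NN^{-d}\log\mathbb P(\pi^N\in O)\ge-I_\gamma(\bar\pi).
\]
By Corollary \ref{dense}, the infimum of $I_\gamma$ over an open set equals its infimum over the steered paths in that set. This proves the lower bound.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{compact}]
By Lemma \ref{chain}, the integrals $\int_{t_n}^T\|\nabla\pi^n_s\|_2^2\,ds$ are bounded. Take the field $\pm\Lambda e\,\mathbf 1_{[s,s')}$ in \eqref{action}, where $e\in C^\infty(\T)$ and $t_n\le s<s'\le T$. The Cauchy--Schwarz inequality gives
\[
|\la\pi^n_{s'}-\pi^n_s,e\ra|\le C/\Lambda+C_{\Lambda,e}(s'-s)^{1/2}.
\]
Since $\Lambda$ is arbitrary, the extended curves are equicontinuous. As $X$ is compact, a subsequence converges in $C([0,T];X)$ to a curve $\pi$ with $\pi_t=\rho$. The energy bound shows that $\pi\in L^2(t,T;H^1)$ and that
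\[
\mathbf 1_{[t_n,T]}\nabla\pi^n\rightharpoonup\mathbf 1_{[t,T]}\nabla\pi\qquad\text{in }L^2((0,T)\times\T).
\]
Statement (i) follows from the inequality $\|f\|_2^2\le\|f\|_{H^{-1}}\|f\|_{H^1}$.

By (i), $\mathbf 1_{[t_n,T]}Q(\pi^n)\to\mathbf 1_{[t,T]}Q(\pi)$ in $L^2$ for every continuous $Q$. Consequently,
\[
\mathbf 1_{[t_n,T]}D(\pi^n)\nabla\pi^n\rightharpoonup\mathbf 1_{[t,T]}D(\pi)\nabla\pi .
\]
So for each field $G$ on $[0,T]$, the functional $J_G(\pi^n)$ on $[t_n,T]$ converges to $J_G(\pi)$ on $[t,T]$. Taking the supremum over $G$ gives (ii). The same convergences allow us to pass to the limit in the weak form of \eqref{state}, which gives (iii).
\end{proof}

\end{document}
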